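\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,hyperref}
\usepackage[inline]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\scF}{\mathscr{F}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\scH}{\mathscr{H}}
\newcommand{\scL}{\mathscr{L}}
\newcommand{\scM}{\mathscr{M}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\scQ}{\mathscr{Q}}
\newcommand{\scX}{\mathscr{X}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gr}{Gr}
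\DeclareMathOperator{\LG}{LG}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}

\title[Conormal varieties and rational singularities]{Conormal varieties of Schubert varieties and rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the conormal variety of a Schubert variety in a cominuscule flag variety, and prove that its normalization has rational singularities. Outside the Lagrangian Grassmannians, the conormal variety itself has rational singularities and is therefore Cohen--Macaulay. For Grassmannians this settles a conjecture of Knutson and Zinn-Justin. In that case we also determine the Gorenstein conormal varieties and compute the corresponding Hodge filtrations. Our main tool is that the normalization of any orbit closure of a spherical subgroup in a flag variety has rational singularities.
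\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X=G/P$ be a complex cominuscule flag variety, that is, a Grassmannian, a smooth quadric, a Lagrangian Grassmannian, a spinor variety, or one of the two exceptional spaces $E_6/P_1$ and $E_7/P_7$. Fix a Borel subgroup $B\subseteq P$ and a Schubert variety $Y\subseteq X$. Our subject is the \emph{conormal variety} $N_Y\subseteq T^*X$, the closure of the conormal bundle of the smooth locus of $Y$. These varieties are the possible components of the characteristic variety of a $B$-equivariant $\scD_X$-module, and the moment map sends them onto closures of orbital varieties.

Schubert varieties have rational singularities \cite{BK}, but far less is known about $N_Y$. Knutson and Zinn-Justin \cite{KZ} conjectured that it is normal and Cohen--Macaulay whenever $X$ is a Grassmannian. We prove this, and we determine the cominuscule spaces to which the statement extends.

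\vspace{5mm}

Earlier results rest on explicit models of $N_Y$. The conormal variety of a determinantal variety is a variety of circular complexes, which is Cohen--Macaulay by Strickland \cite{Str}; see also \cite{MT}. Lakshmibai and Singh \cite{LS}, building on \cite{LRS}, realize $N_Y$ as an open subset of an affine Schubert variety when the Schubert variety Poincar\'e dual to $Y$ is smooth. In a Grassmannian this means that $Y$ is defined by a single incidence condition. For general $Y$, Singh \cite{Sin1} constructs a resolution of $N_Y$ and, in types A and C, finds set-theoretic equations.

We rely instead on the fact that $B$ has finitely many orbits in $T^*X$. Recall that a subgroup $H$ of a connected reductive group $G$ is \emph{spherical} if it has finitely many orbits in $G/B$. Our first result, Corollary \ref{cor-homogeneous}, concerns all such subgroups:

\begin{thm}\label{thm-spherical-intro}
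Let $H$ be a connected spherical subgroup of $G$. Then the normalization of every $H$-orbit closure in $G/B$ has rational singularities.
\end{thm}

\noindent Brion \cite{Bri01,Bri03} proved that \emph{multiplicity-free} orbit closures have rational singularities. In general an orbit closure need be neither normal nor Cohen--Macaulay, as examples recorded in \cite{Bri01} show. We follow the descending induction of Seshadri \cite{Ses} and Brion, which shows that the bad locus is stable under every minimal parabolic subgroup. The new point is to run the induction over all finite equivariant covers of orbit closures, with a second induction on the degree. This removes the hypothesis on multiplicities.

\vspace{5mm}

In $T^*X$, which is not homogeneous, the induction only shows that the bad locus is $G$-stable. However, a non-empty $G$-stable set has points over the open Schubert cell, and over that cell the orbit closures can be moved into the homogeneous space $G/L$, where $L$ is a Levi subgroup of $P$. This gives our main result, Theorem \ref{thm-main}:

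\begin{thm}\label{thm-main-intro}
Let $Y$ be a Schubert variety in a cominuscule flag variety $X$.
\begin{enumerate}[label=\roman*)]
\item The normalization of $N_Y$ has rational singularities.
\item If $X$ is not a Lagrangian Grassmannian $\LG(n,2n)$ with $n\geq 3$, then $N_Y$ has rational singularities. In particular, it is normal and Cohen--Macaulay.
\end{enumerate}
\end{thm}

\noindent The exception is necessary: every $\LG(n,2n)$ with $n\geq3$ has a Schubert variety whose conormal variety is not Cohen--Macaulay (Example \ref{eg-LG}). When $G$ is simply laced, our proof gives rational singularities for every $B$-orbit closure in $T^*X$. The closest results of this kind are those of Achinger and Perrin \cite{AP}, on products of two cominuscule flag varieties, and of Bender and Perrin \cite{BP}, on nilpotent elements of height two.

With the Cohen--Macaulay property established, being Gorenstein becomes a question about the canonical class. Theorem \ref{thm-gor} and Corollary \ref{cor-hodge} answer it for Grassmannians:

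\begin{thm}\label{thm-gor-intro}
Let $Y$ be a Schubert variety in a Grassmannian. Then $N_Y$ is Gorenstein if and only if $Y$ is Gorenstein. In that case the Hodge filtration on the intersection cohomology $\scD_X$-module of $Y$ is the order filtration generated by $\omega_Y$, and its associated graded module is a line bundle on $N_Y$.
\end{thm}

\vspace{5mm}

Section \ref{sec-covers} carries out the induction and proves Theorem \ref{thm-spherical-intro}. Section \ref{sec-levi} applies it to a single cotangent fiber. We prove Theorem \ref{thm-main-intro} in Section \ref{sec-main} and Theorem \ref{thm-gor-intro} in Section \ref{sec-gor}. Section \ref{sec-eg} collects examples.

\section{Covers of orbit closures}\label{sec-covers}

Varieties are irreducible and quasi-projective over $\bC$. A variety $V$ has \emph{rational singularities} if it is normal and $R^ir_*\scO_{V'}=0$ for $i>0$, where $r:V'\to V$ is a resolution. Such a variety is Cohen--Macaulay. We need the following case of a theorem of Koll\'ar.

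\begin{thm}[Theorem 7.1 \cite{Kol}]\label{thm-kollar}
Let $h:W'\to W$ be a surjective projective morphism from a smooth variety to a variety with rational singularities. If the general fiber is $\bP^1$, then $R^ih_*\scO_{W'}=0$ for all $i>0$.
\end{thm}

\noindent The reference treats projective varieties. To reduce to that case, compactify a resolution of $W$ and replace $W'$ by a smooth birational model mapping to it.

In this section $G$ is any connected reductive group and $B$ is a Borel subgroup.

\begin{hyp}\label{hyp}
We consider a $G$-variety $\scX$ and a $B$-stable open subset $\scX_0$ such that:
\begin{enumerate}[label=\alph*)]
\item $B$ has finitely many orbits in $\scX$;
\item $\scX_0$ meets every $G$-orbit of $\scX$.
\end{enumerate}
\end{hyp}

By a), every $B$-stable closed subvariety of $\scX$ is a $B$-orbit closure.

\subsection{Minimal parabolic subgroups}

For a simple root $\alpha$, let $P_\alpha\supseteq B$ be the minimal parabolic subgroup. The action map
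\[
p:P_\alpha\times^B\scX\longrightarrow \scX,\qquad [g,x]\mapsto gx,
\]
is isomorphic to the projection $\bP^1\times\scX\to\scX$. A $B$-equivariant coherent sheaf $\scF$ on $\scX$ induces a $P_\alpha$-equivariant coherent sheaf $\ind\scF$ on $P_\alpha\times^B\scX$. Since $P_\alpha\to P_\alpha/B$ is locally trivial, induction is exact and commutes with higher direct images. Set
\[
D^j_\alpha\scF:=R^jp_*(\ind\scF).
\]
These sheaves vanish for $j\geq2$, and $D^1_\alpha\scO_\scX=0$. The next observation is the basis of the arguments in \cite{Ses,Bri01}.

\begin{lem}\label{lem-support}
If $D^0_\alpha\scF=0$, then $\supp\scF$ is $P_\alpha$-stable.
\end{lem}

\begin{proof}
Suppose that $x\in\supp\scF$ but $P_\alpha x\not\subseteq\supp\scF$. The fiber of $\supp(\ind\scF)$ over $x$ is $\{gB\mid g^{-1}x\in\supp\scF\}$. This is a non-empty proper closed subset of $\bP^1$, so it is finite. Hence $\supp(\ind\scF)$ is finite over a neighborhood of $x$, and $D^0_\alpha\scF$ is non-zero at $x$.
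\end{proof}

\subsection{Rational singularities}

\begin{defn}\label{def-cover}
A \emph{$B$-cover} is a finite $B$-equivariant morphism $f:V\to\scX$ from a normal $B$-variety. It need not be surjective. Its \emph{degree} is the degree of $V\to f(V)$.
\end{defn}

The image $f(V)$ has a dense $B$-orbit. Every orbit in $V$ above it has dimension $\dim V$, so its preimage is a single dense orbit. The normalization of an orbit closure is a $B$-cover of degree one.

\begin{prop}\label{prop-rational}
Assume Hypotheses \ref{hyp}. Suppose that, for every $B$-cover $f:V\to\scX$, the open set $f^{-1}(\scX_0)$ has rational singularities. Then every $B$-cover has rational singularities.
\end{prop}

\begin{proof}
Let $f:V\to\scX$ be a $B$-cover with image $Z$. We use induction on the codimension of $Z$ and, for fixed codimension, on the degree. Choose a $B$-equivariant projective resolution $r:V'\to V$, and set
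\[
\scH^i:=R^i(fr)_*\scO_{V'}=f_*R^ir_*\scO_{V'},\qquad \Sigma:=\bigcup_{i>0}\supp\scH^i .
\]
The closed $B$-stable set $\Sigma$ is the image of the non-rational locus of $V$, and it misses $\scX_0$. We will show that it is stable under each $P_\alpha$. It is then $G$-stable, hence empty by Hypotheses \ref{hyp}.b).

Fix $\alpha$. The smooth variety $W':=P_\alpha\times^BV'$ has a dense $P_\alpha$-orbit and a projective equivariant morphism $q:W'\to\scX$ with image $P_\alpha Z$. Take its Stein factorization
\[
W'\xrightarrow{\ h\ }W\longrightarrow\scX .
\]
The variety $W$ is normal, carries an action of $P_\alpha$, and is finite and equivariant over $\scX$. In particular it is a $B$-cover. Since $W$ is affine over $\scX$ and $r_*\scO_{V'}=\scO_V$, the restriction of $h$ to $V'\subseteq W'$ descends to a finite morphism $g:V\to W$ over $\scX$.

\emph{Case 1: $g$ is an isomorphism.} Then $P_\alpha$ acts on $V$ compatibly with $f$. It preserves the non-rational locus, so it preserves $\Sigma$.

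\emph{Case 2: $g$ is not an isomorphism.} We claim that
\begin{equation}\label{eqn-vanishing}
R^iq_*\scO_{W'}=0\quad\text{for all } i>0 .
\end{equation}

If $P_\alpha Z\neq Z$, then $\dim P_\alpha Z=\dim Z+1=\dim W'$. So $h$ is birational, and $W$ has rational singularities by the induction on codimension. This gives \eqref{eqn-vanishing}.

If $P_\alpha Z=Z$, then $g$ is a finite surjection of normal varieties. Not being an isomorphism, it has degree at least two. So $W$ has smaller degree than $V$, and has rational singularities by the induction on degree. A general fiber of $h$ is a smooth connected projective curve. It meets the dense $P_\alpha$-orbit of $W'$ in an orbit of a linear algebraic group, namely the stabilizer of the point below. The curve is therefore $\bP^1$, and Theorem \ref{thm-kollar} gives \eqref{eqn-vanishing}.

Now factor $q$ through $P_\alpha\times^B\scX$. The Leray spectral sequence reads
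\[
E_2^{j,i}=D^j_\alpha\scH^i\ \Longrightarrow\ R^{i+j}q_*\scO_{W'} .
\]
It has only two columns, so it degenerates. By \eqref{eqn-vanishing} we get $D^0_\alpha\scH^i=0$ for all $i>0$, and Lemma \ref{lem-support} shows that $\Sigma$ is $P_\alpha$-stable.
\end{proof}

\subsection{Normality}

For normality we use Brion's argument \cite{Bri01}, which we reproduce in order to keep track of $\scX_0$. Connectedness of the stabilizers supplies his multiplicity-free condition.

\begin{lem}\label{lem-birational}
Assume Hypotheses \ref{hyp}.a), and suppose that the stabilizer $B_x$ is connected for every $x\in\scX$. If $Z$ is a $B$-orbit closure with $P_\alpha Z\neq Z$, then $P_\alpha\times^BZ\to P_\alpha Z$ is birational.
\end{lem}

\begin{proof}
Write $Z=\overline{Bz}$. The map is generically finite, and its degree is the index of $B_z$ in $(P_\alpha)_z$. So it suffices to show that $(P_\alpha)_z$ is connected. This group is conjugate to $(P_\alpha)_y$, where $y$ lies in the open $B$-orbit of $P_\alpha z$. The quotient $(P_\alpha)_y/B_y$ is open in $P_\alpha/B\simeq\bP^1$, hence connected. As $B_y$ is connected, so is $(P_\alpha)_y$.
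\end{proof}

\begin{prop}\label{prop-normal}
Assume Hypotheses \ref{hyp}. Suppose that $B_x$ is connected for every $x\in\scX$, and that every $B$-orbit closure is normal at its points in $\scX_0$. Then every $B$-orbit closure in $\scX$ is normal.
\end{prop}

\begin{proof}
We use induction on the codimension of the orbit closure $Z$. Let $\nu:Z^\nu\to Z$ be the normalization and $\scQ:=\nu_*\scO_{Z^\nu}/\scO_Z$. As in Proposition \ref{prop-rational}, it suffices to show that $\supp\scQ$ is stable under each $P_\alpha$. This is clear if $P_\alpha Z=Z$.

Otherwise $P_\alpha Z$ is normal by induction. By Lemma \ref{lem-birational}, both $D^0_\alpha\scO_Z$ and $D^0_\alpha(\nu_*\scO_{Z^\nu})$ equal $\scO_{P_\alpha Z}$. Moreover $D^1_\alpha\scO_Z$ is a quotient of $D^1_\alpha\scO_\scX=0$. The long exact sequence gives $D^0_\alpha\scQ=0$, and Lemma \ref{lem-support} applies.
\end{proof}

\begin{cor}\label{cor-homogeneous}
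Let $H\subseteq G$ be a connected spherical subgroup.
\begin{enumerate}[label=\roman*)]
\item Every $B$-cover of $G/H$ has rational singularities.
\item If $H\cap B'$ is connected for every Borel subgroup $B'$ of $G$, then every $B$-orbit closure in $G/H$ is normal.
\item The normalization of every $H$-orbit closure in $G/B$ has rational singularities.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\scX=G/H$ and let $\scX_0$ be the open $B$-orbit. Its preimage in a $B$-cover, or in a $B$-orbit closure, is empty or a single orbit, and so is smooth. Thus i) and ii) follow from Propositions \ref{prop-rational} and \ref{prop-normal}.

Inversion in $G$ identifies the preimage of an $H$-orbit closure in $G/B$ with the preimage of a $B$-orbit closure in $G/H$. Normalization commutes with smooth base change, and rational singularities ascend and descend along smooth surjections. So i) implies iii).
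\end{proof}

\section{Orbits in a cotangent fiber}\label{sec-levi}

\begin{conv}\label{conv}
From now on $G$ is simple and adjoint, $T\subseteq B$ is a maximal torus, and $\varpi^\vee$ is a minuscule coweight. Thus every positive root pairs with $\varpi^\vee$ to $0$ or $1$. Let $L$ be the centralizer of $\varpi^\vee$, and put $B_L:=B\cap L$. Let $P=LU\supseteq B$ be the associated parabolic subgroup and $LU^-$ its opposite. The unipotent radical $U$ is abelian, so it acts trivially on its Lie algebra $\fu$. We have
\[
X=G/P,\qquad T^*X=G\times^P\fu .
\]
\end{conv}

\subsection{The symmetric space}

Conjugation by $\varpi^\vee(-1)$ is an involution $\theta$ of $G$, and $L$ is the identity component of $G^\theta$. We use the following standard facts, for which see \cite{Mat,Spr} and Section VI.7 of \cite{Kna}.
\begin{itemize}
\item The subgroup $L$ is spherical.
\item Every Borel subgroup of $G$ contains a $\theta$-stable maximal torus.
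\item Every $\theta$-stable maximal torus is $L$-conjugate to $c_STc_S^{-1}$ for some set $S$ of strongly orthogonal roots of $\fu$. Here $c_S=\prod_{\gamma\in S}\exp\big(\frac{\pi}{4}(e_{-\gamma}-e_\gamma)\big)$ is the Cayley transform formed from $\mathfrak{sl}_2$-triples $(e_\gamma,\gamma^\vee,e_{-\gamma})$.
\item Such a set $S$ has at most two elements for quadrics and for $E_6/P_1$, and at most three for $E_7/P_7$.
\end{itemize}

The next lemma implies that $G/L$ is multiplicity-free in the simply laced case; compare \cite{AP}.

\begin{lem}\label{lem-connected}
If $G$ is simply laced, then $L\cap B'$ is connected for every Borel subgroup $B'$.
\end{lem}

\begin{proof}
Write $B'=T'U'$, with $T'$ a $\theta$-stable maximal torus and $U'$ the unipotent radical. The group $B'\cap\theta(B')$ is the semidirect product of the $\theta$-stable groups $T'$ and $U'\cap\theta(U')$. The fixed subgroup of the second factor is unipotent, hence connected, hence contained in $L$. It therefore suffices to show that $T'\cap L$ is connected. We may assume that $T'=c_STc_S^{-1}$.

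The element $\varpi^\vee-\frac12\sum_{\gamma\in S}\gamma^\vee$ commutes with all $e_{\pm\gamma}$ for $\gamma\in S$. A computation in $\mathfrak{sl}_2$ then gives
\[
\Ad(c_S^{-1})\varpi^\vee=\varpi^\vee-\frac12\sum_{\gamma\in S}\gamma^\vee\pm\frac12\sum_{\gamma\in S}(e_\gamma+e_{-\gamma}).
\]
So $T'\cap L$ is conjugate to $\bigcap_{\gamma\in S}\ker\gamma\subseteq T$. Since $G$ is adjoint, this group is connected provided that $\bZ S$ is saturated in the root lattice.

Suppose it is not saturated, and normalize the roots to have square length $2$. If $\sum a_\gamma\gamma$ lies in the root lattice, pairing with $\gamma$ shows that $2a_\gamma\in\bZ$. Hence the root lattice contains $\nu=\frac12\sum_{\gamma\in S'}\gamma$ for some non-empty $S'\subseteq S$. The root lattice is even and $(\nu,\nu)=|S'|/2$, so $|S'|\geq4$. This leaves only Grassmannians and spinor varieties. There the roots of $\fu$ are the $\varepsilon_i-\varepsilon_j$ with $i\leq k<j$, respectively the $\varepsilon_i+\varepsilon_j$. Orthogonal ones involve disjoint sets of indices. So $\nu$ has a coordinate equal to $\frac12$ and does not lie in the root lattice, a contradiction.
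\end{proof}

\subsection{The nilradical}

The $B_L$-orbits in $\fu$ were classified by Panyushev \cite{Pan}. Their relation to Borel orbits in $G/L$, which we use now, appears in \cite{GM}.

\begin{prop}\label{prop-levi}
With the notation of Convention \ref{conv}:
\begin{enumerate}[label=\roman*)]
\item The group $B_L$ has finitely many orbits in $\fu$, and every $B_L$-cover of $\fu$ has rational singularities.
\item If $G$ is simply laced, then all stabilizers of $B_L$ in $\fu$ are connected and all $B_L$-orbit closures in $\fu$ are normal.
\end{enumerate}
\end{prop}

\begin{proof}
The group $B':=U^-B_L$ is a Borel subgroup of $G$, and
\[
U^-\times\fu\longrightarrow G/L,\qquad (v,u)\mapsto v\exp(u)L,
\]
is an open immersion. It is $B'$-equivariant for the action
\[
(v'b)\cdot(v,u)=(v'bvb^{-1},\Ad(b)u),\qquad v'\in U^-,\ b\in B_L .
\]
The $B'$-orbits in its image are the products of $U^-$ with the $B_L$-orbits in $\fu$, and the stabilizer of $(1,u)$ is $(B_L)_u$. This gives the finiteness in i). It also gives ii), by Lemma \ref{lem-connected} and Corollary \ref{cor-homogeneous}.ii).

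Let $V\to\fu$ be a $B_L$-cover. Then $U^-\times V$ is a normal $B'$-variety, finite and equivariant over $U^-\times\fu$. Let $Z$ be the closure of its image in $G/L$, and let $\overline V$ be the normalization of $Z$ in the function field of $U^-\times V$. The action of $B'$ extends to $\overline V$, because $B'\times\overline V$ is normal and $\overline V\to Z$ is finite. So $\overline V$ is a $B'$-cover of $G/L$, and it has rational singularities by Corollary \ref{cor-homogeneous}.i). The same then holds for its open subset $U^-\times V$, and hence for $V$.
\end{proof}

\section{Main results}\label{sec-main}

Write $\pi:T^*X\to X$ for the projection. The goal of this section is:

\begin{thm}\label{thm-main}
Let $Y$ be a Schubert variety in a cominuscule flag variety $X$. The normalization of $N_Y$ has rational singularities. If $X$ is not $\LG(n,2n)$ with $n\geq3$, then $N_Y$ itself has rational singularities.
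\end{thm}

\subsection{Orbit closures in the cotangent bundle}

\begin{prop}\label{prop-cotangent}
The group $B$ has finitely many orbits in $T^*X$, and every $B$-cover of $T^*X$ has rational singularities. If $G$ is simply laced, then every $B$-orbit closure in $T^*X$ has rational singularities.
\end{prop}

\begin{proof}
The Schubert cells are $C_w=BwP/P$, where $w$ ranges over the minimal length coset representatives. For such $w$,
\[
w^{-1}Bw\cap P=B_L\ltimes(U\cap w^{-1}Bw),
\]
and the second factor acts trivially on $\fu$. So the $B$-orbits in $\pi^{-1}(C_w)$ correspond to the $B_L$-orbits in $\fu$, and the stabilizer of $[w,u]$ in $B$ is conjugate to $(B_L)_u\ltimes(U\cap w^{-1}Bw)$. By Proposition \ref{prop-levi}, there are finitely many orbits, and the stabilizers are connected when $G$ is simply laced.

Now let $C_w$ be the open cell, and put $\scX=T^*X$ and $\scX_0=\pi^{-1}(C_w)$. Every $G$-orbit in $T^*X$ surjects onto $X$, so Hypotheses \ref{hyp} hold.

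A unipotent subgroup of $B$ acts simply transitively on $C_w$. Hence any $B$-variety with an equivariant map to $C_w$ is the product of $C_w$ and its fiber over $wP$, and $B_L\simeq wB_Lw^{-1}$ acts on this fiber. In particular, for a $B$-cover $f:V\to T^*X$, the open set $f^{-1}(\scX_0)$ is empty or is the product of $C_w$ and a $B_L$-cover of $\fu$. It has rational singularities by Proposition \ref{prop-levi}.i). So every $B$-cover has rational singularities, by Proposition \ref{prop-rational}.

Likewise, a $B$-orbit closure meets $\scX_0$ in the empty set or in the product of $C_w$ and a $B_L$-orbit closure in $\fu$. If $G$ is simply laced, this product is normal by Proposition \ref{prop-levi}.ii). Proposition \ref{prop-normal} then shows that every $B$-orbit closure is normal, and is therefore itself a $B$-cover.
\end{proof}

\subsection{Odd quadrics}

\begin{lem}\label{lem-quadric}
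If $X\subseteq\bP^{2m}$ is a smooth quadric, then $N_Y$ is normal for every Schubert variety $Y$.
\end{lem}

\begin{proof}
Let $E_1\subset\dots\subset E_m$ be the isotropic flag fixed by $B$. The singular Schubert varieties are $Y=X\cap\bP(E_i^\perp)$ for $1\leq i\leq m-1$. It suffices to work in the standard affine chart around the $B$-fixed point, since its $B$-translates cover $X$. In this chart
\[
Y=\{0\}\times\bC^{i-1}\times\{q=0\}\subseteq\bC^{i-1}\times\bC^{i-1}\times\bC^{d},
\]
where $q$ is a non-degenerate quadratic form in $d=2(m-i)+1\geq3$ variables. Identify $\bC^d$ with its dual using $q$. The conormal variety of $\{q=0\}$ is then
\begin{equation}\label{eqn-quadric}
\{(sv,tv)\mid q(v)=0,\ s,t\in\bC\}\subseteq\bC^d\otimes\bC^2 .
\end{equation}
This is the cone of highest weight vectors in an irreducible representation of $\mathrm{SO}_d\times\mathrm{SL}_2$. It is normal because flag varieties are projectively normal \cite{BK}.
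\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The conormal variety is irreducible, closed and $B$-stable, so it is a $B$-orbit closure in $T^*X$. Its normalization is a $B$-cover. Proposition \ref{prop-cotangent} gives the first assertion, and it gives the second when $G$ is simply laced. The remaining spaces are the odd quadrics, including $\LG(2,4)$, and the $\LG(n,2n)$ with $n\geq3$. For odd quadrics, combine the first assertion with Lemma \ref{lem-quadric}.
\end{proof}

\section{Gorenstein conormal varieties}\label{sec-gor}

In this section $X=\Gr(k,n)$, and we replace $G$ by $\mathrm{SL}_n$. We also write $\pi$ for the projection $N_Y\to Y$.

\subsection{The canonical class}

Write $Y=\overline{BwP}/P$, where $w$ is a permutation with $w(1)<\dots<w(k)$ and $w(k+1)<\dots<w(n)$. An \emph{inversion} is a pair $(i,j)$ with $i\leq k<j$ and $w(i)>w(j)$. We call it a \emph{corner} if $w(i)=w(j)+1$.

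The normal variety $Z:=\overline{BwB}/B$ maps birationally onto $Y$. Its Schubert divisors $D_{ij}$ are indexed by the inversions: $D_{ij}$ belongs to the permutation obtained from $w$ by swapping the entries in positions $i$ and $j$. Put $\scL(\lambda):=G\times^B\bC_{-\lambda}$, and let $\rho$ be half the sum of the positive roots. The formulas of Chevalley and Ramanathan (see \cite{BK,Ram}) state that
\begin{equation}\label{eqn-chevalley}
\scL(\lambda)|_Z\sim\sum\langle\lambda,\varepsilon_i-\varepsilon_j\rangle D_{ij},\qquad K_Z\sim-\sum(1+j-i)D_{ij}.
\end{equation}
The $D_{ij}$ that map onto divisors of $Y$ are those indexed by corners. Their images form a basis of the class group of $Y$, and their sum is the class of $\scO(1)$, which generates the Picard group. This recovers a known criterion, cf. \cite{WY}: if a positive multiple of $K_Y$ is Cartier, then $j-i$ takes the same value $h$ at every corner; and in that case $Y$ is Gorenstein, with $\omega_Y\simeq\scO(-h-1)$.

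\begin{thm}\label{thm-gor}
The variety $N_Y$ is Gorenstein if and only if $Y$ is Gorenstein. In that case
\begin{equation}\label{eqn-omega}
\omega_{N_Y}\simeq\pi^*\big(\omega_Y^{\otimes2}\otimes\omega_X^{-1}|_Y\big).
\end{equation}
\end{thm}

\begin{proof}
Over the smooth locus of $Y$, formula \eqref{eqn-omega} holds by adjunction. So if $\omega_{N_Y}$ is invertible, restricting it to the zero section shows that $2K_Y$ is Cartier. Hence $Y$ is Gorenstein.

Conversely, suppose that $j-i=h$ at every corner. By Theorem \ref{thm-main}, it suffices to prove \eqref{eqn-omega} as an equality of Weil divisor classes. The conormal space of $C_w$ at $wP$ is identified with the $B$-submodule $\fu_w\subseteq\fu$ spanned by the root spaces whose roots $\beta$ satisfy $w\beta>0$. The vector bundle $\widetilde N:=\overline{BwB}\times^B\fu_w$ over $Z$ therefore has a proper birational morphism $b:\widetilde N\to N_Y$. Let $\widetilde D_{ij}\subseteq\widetilde N$ be the preimage of $D_{ij}$.

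The class $K_{\widetilde N}$ is the pullback of $K_Z+\scL(\delta)$, where $\delta$ is the sum of the roots of $\fu_w$. The sum of all roots of $\fu$ corresponds to $-K_X$, and the roots omitted from $\fu_w$ sum to $\rho-w^{-1}\rho$. So \eqref{eqn-chevalley} gives
\[
K_{\widetilde N}+b^*\pi^*(K_X|_Y)\sim\sum c_{ij}\widetilde D_{ij},\qquad c_{ij}=-1-2(j-i)-\big(w(i)-w(j)\big).
\]
The pullback of $2K_Y$ is $-(2h+2)\sum\widetilde D_{ij}$. After applying $b_*$, the theorem follows from the next claim.

\emph{Claim:} If $b$ does not contract $\widetilde D_{ij}$, then $c_{ij}=-2h-2$.

\emph{Proof of Claim:} Let $Q\subseteq P$ be generated by $B$ and the simple reflections $s_m$ with $m\neq k$ and $w(m+1)=w(m)+1$. These reflections permute the roots of $\fu_w$, so $\fu_w$ is $Q$-stable. Thus $b$ factors through the corresponding vector bundle over the image of $Z$ in $G/Q$.

If $w(i-1)=w(i)-1$, the permutation belonging to $D_{ij}$ has a descent at $i-1$. If $w(j+1)=w(j)+1$, it has a descent at $j$. In either case $D_{ij}$ is contracted in $G/Q$, and $b$ contracts $\widetilde D_{ij}$. So we must have $w(i)-1=w(j')$ for some $j'>k$, and $w(j)+1=w(i')$ for some $i'\leq k$. That is, $(i,j')$ and $(i',j)$ are corners.

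The integers in the interval $[w(j),w(i)]$ are $w(i'),\dots,w(i)$ together with $w(j),\dots,w(j')$. Hence $w(i)-w(j)=(i-i')+(j'-j)+1$, and
\[
c_{ij}=-2-(j-i')-(j'-i)=-2h-2 .\qedhere
\]
\end{proof}

\subsection{The Hodge filtration}

Let $\scM$ be the right $\scD_X$-module underlying the intersection cohomology Hodge module of $Y$. Index its Hodge filtration so that the first non-zero piece is $F_0\scM$, and let $\scG$ be the coherent sheaf on $T^*X$ defined by $\gr^F\scM$. We use three known facts.
\begin{itemize}
\item $F_0\scM=\omega_Y$, since $Y$ has rational singularities \cite{Sai91}.
\item $\scG$ is Cohen--Macaulay, and a polarization gives $\scG\simeq\mathscr{E}xt^{\dim X}(\scG,\pi^*\omega_X)$; see Sections 5.1 and 5.2 of \cite{Sai88}.
\item The characteristic cycle of $\scM$ is $N_Y$, with multiplicity one \cite{BFL}.
\end{itemize}

\begin{cor}\label{cor-hodge}
If $Y$ is Gorenstein, then $\scG\simeq\pi^*\omega_Y$, and $F_p\scM=\omega_Y\cdot F_p\scD_X$ for all $p\geq0$.
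\end{cor}

\begin{proof}
By the last two facts, $\scG$ is a torsion-free sheaf of rank one on $N_Y$. Since $\omega_{T^*X}$ is trivial, its self-duality reads $\scG\simeq\mathscr{H}om(\scG,\omega_{N_Y}\otimes\pi^*\omega_X)$. By \eqref{eqn-omega}, the sheaf $\scG':=\scG\otimes\pi^*\omega_Y^{-1}$ then carries a perfect pairing with values in $\scO_{N_Y}$.

The inclusion of $F_0\scM$ defines a section $s$ of $\scG'$, which generates $\scG'$ over the smooth locus of $Y$. There the function $\langle s,s\rangle$ is a unit on a vector bundle, so it comes from the base. As $Y$ is normal and projective, it is a non-zero constant. Hence $\scO_{N_Y}s$ is a direct summand of $\scG'$. Its complement is torsion-free of rank zero, so it vanishes. Thus $\gr^F\scM$ is generated by $F_0\scM$, which proves both assertions.
\end{proof}

\section{Examples}\label{sec-eg}

\subsection{Type A}

\begin{eg}
In $\Gr(3,6)$, let $Y=\{V\mid\dim(V\cap\bC^2)\geq1,\ \dim(V\cap\bC^4)\geq2\}$. Both $Y$ and its Poincar\'e dual are singular, so \cite{LS} does not apply. Here $w=246135$, with corners $(1,4)$, $(2,5)$ and $(3,6)$. So $h=3$, and $N_Y$ is a nine-dimensional Gorenstein variety with rational singularities and canonical sheaf $\pi^*\scO(-2)$.
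\end{eg}

\begin{eg}
Let $Y'\subseteq\GL_n/B$ be the Schubert variety of a permutation avoiding $3412$. By \cite{Ful}, its preimage in $\GL_n$ is defined by conditions $\dim(A\bC^{q_i}\cap\bC^{p_i})\geq r_i$, with both $(p_i)$ and $(q_i)$ weakly increasing. As Singh observed \cite{Sin2}, sending $A$ to its graph identifies this preimage with an open subset of a Schubert variety in $\Gr(n,2n)$, relative to the flag $\bC^{q_i}\oplus\bC^{p_i}$. Conormal varieties commute with smooth pullback. So the conormal variety of $Y'$ in $T^*(\GL_n/B)$ also has rational singularities.
\end{eg}

\begin{rem}
Theorem \ref{thm-gor} does not extend to quadrics. For any $d\geq3$, the variety \eqref{eqn-quadric} is the cone over the product of a quadric of dimension $d-2$ and $\bP^1$, embedded by $\scO(1,1)$. This product has canonical sheaf $\scO(2-d,-2)$. So the cone is Gorenstein only for $d=4$, although the hypersurface $\{q=0\}$ is always Gorenstein.
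\end{rem}

\subsection{Lagrangian Grassmannians}

\begin{eg}\label{eg-LG}
Let $n\geq3$, let $E$ be an isotropic plane, and let $Y\subseteq\LG(n,2n)$ consist of the Lagrangians meeting $E$ non-trivially. We show that $N_Y$ is neither normal nor Cohen--Macaulay.

Near a Lagrangian $E\oplus E'$, the space $\LG(n,2n)$ is the space of symmetric forms on $E\oplus E'$, and $Y$ consists of the forms whose kernel meets $E$. So $Y$ is locally the product of $S^2E'^*$ and
\[
C=\{(s\ell^2,\ell\otimes b)\mid s\in\bC,\ \ell\in E^*,\ b\in E'^*\}\subseteq S^2E^*\oplus(E^*\otimes E'^*).
\]
Let $v\in E$ span $\ker\ell$. Differentiating the parametrization shows that the conormal vectors at a general point of $C$ are the pairs $(vv',v\otimes a)$, with $v'\in E$ and $a\in E'$, that satisfy
\[
s\,\ell(v')+b(a)=0 .
\]
As $[v]$ varies, this equation defines a bundle $W\to\bP(E)$ of irreducible quadric cones, with a proper surjection $W\to N_C$. Both varieties have dimension $2n-1$.

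A point of $N_C$ determines $[v]$ unless $s$, $b$ and $a$ all vanish. So $W\to N_C$ is injective away from the three-dimensional space $S^2E$ of covectors at the origin. A covector $v_1v_2\in S^2E$ with $v_1,v_2$ linearly independent has exactly two preimages. Near such a point, $N_C$ is the union of two analytic subsets of pure dimension $2n-1$, which meet in codimension at least $2n-4\geq2$. Hence $N_C$ is not normal, and by Hartshorne's connectedness theorem \cite{Har} it is not Cohen--Macaulay. Its normalization nevertheless has rational singularities, by Theorem \ref{thm-main}.
\end{eg}

\end{document}
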